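\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Notation}[Theorem]{Notation}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Setup}[Theorem]{Setup}

\newcommand{\Gal}{{\rm Gal}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\im}{{\rm im}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tG}{\tilde G}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\Part}[2]{\par\medskip\noindent{\sc Part #1. #2.}\ }

\begin{document}

\title{Embedding problems with prescribed inertia\\ over affine curves}
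\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $U$ be a smooth affine curve over an algebraically closed field of characteristic $p$. By work of Raynaud, Harbater and Pop, finite embedding problems for $\pi_1(U)$ with quasi-$p$ kernel have surjective solutions. We show that the solution can be prescribed at all points at infinity, up to any family of $p$-subgroups whose conjugates generate the kernel. Hence the only obstruction to realizing a finite group over $U$ with given inertia groups lies in the tame quotient. This answers a question of Das and proves his Generalized Inertia Conjecture.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$, let $X$ be a smooth connected projective curve over $k$, and let $U=X\setminus B$ with $B$ finite and non-empty. The inverse Galois problem for $U$ asks for the finite quotients of $\pi_1(U)$. The answer was predicted by Abhyankar. Raynaud \cite{Ray} proved that for the affine line they are the {\em quasi-$p$ groups}, that is, the groups generated by their $p$-subgroups, and Harbater \cite{Ha94} treated every $U$. Pop \cite{Pop} and Harbater \cite{Ha03} went on to solve all finite embedding problems for $\pi_1(U)$ with quasi-$p$ kernel.

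These constructions use an inertia group containing a whole Sylow $p$-subgroup of the kernel. Full control at the points of $B$ is available when the kernel is a $p$-group \cite{Katz}, \cite{Ha00}. For other groups even the possible inertia groups are a problem. Let $G$ be a finite group, and for $x\in B$ let $I_x=P_x\rtimes C_x\le G$, with $P_x$ a $p$-group and $C_x$ cyclic of order prime to $p$. Let $N$ be the normal closure of the $P_x$. If a connected $G$-cover of $U$ has inertia groups $I_x$, then its quotient by $N$ is a tame cover with inertia groups $I_xN/N$. Das \cite[Question 1.4]{Das} asked, under an extra hypothesis on the $P_x$, whether every such tame cover arises in this way. For $X=\PP^1$ he conjectured that it does. This is his Generalized Inertia Conjecture, and the case in which all $C_x$ are trivial is his Generalized Purely Wild Inertia Conjecture. The case $U=\A^1$ is Abhyankar's inertia conjecture, see \cite{HOPS}.

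The published results concern particular groups. For the affine line see \cite{BP}, \cite{MP}, \cite{Obus} and \cite{DK}. For other curves, \cite{Das} and \cite{Das2} treat some symmetric groups of degree close to $p$ and, with purely wild inertia, $p$-groups, groups of order not divisible by $p^2$, and certain products of alternating and symmetric groups. We answer the question for all groups and all curves, without the extra hypothesis. In fact we prescribe the local extensions themselves, and we allow the given quotient cover to be wild. For $x\in B$ let $F_x$ be the completion of $k(X)$ at $x$, and fix a decomposition homomorphism $\Gal(F_x)\to\pi_1(U)$.

\begin{MainTheorem}
Let $N$ be a normal subgroup of a finite group $G$ and let $\bar\psi\colon\pi_1(U)\to G/N$ be an epimorphism. For each $x\in B$ let $\phi_x\colon\Gal(F_x)\to G$ be a lift of the restriction of $\bar\psi$, and let $P_x\le N$ be a $p$-subgroup normalized by $\im(\phi_x)$. Suppose that the $G$-conjugates of the $P_x$ generate $N$.

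Then $\bar\psi$ lifts to an epimorphism $\psi\colon\pi_1(U)\to G$ whose restriction to each $\Gal(F_x)$, after conjugation, has image $P_x\cdot\im(\phi_x)$ and is congruent to $\phi_x$ modulo $P_x$.
\end{MainTheorem}

At the points with $P_x=1$ the local extension is prescribed exactly. The answer to the question of Das is Corollary \ref{das}. On the way we show that an embedding problem with {\em arbitrary} kernel has a weak solution that is prescribed at all points of $B$ but one (Theorem \ref{allbutone}).

Our patching resembles the solution of split embedding problems over the arithmetic disc by Fehm and Paran \cite{FP}. They build the kernel from patches at totally split primes, where the given extension causes no twisting. They meet the growth conditions on these patches by strong approximation and by moving all errors into one unconstrained patch. We work on curves over a complete field of characteristic $p$. The patches are unramified covers of small discs over which the given cover splits, and the errors are moved to a single point above $B$, where $P_x$ absorbs them (Proposition \ref{oneplace} and Lemma \ref{removal}). Approximation of $p$-group covers of rigid curves goes back to Raynaud \cite{Ray} and Garuti \cite{Gar}.

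The main work is to find enough patches. In Section 4 we split an arbitrary branch point into branch points of prescribed types, using the connectedness of the reduction of a Hurwitz curve. In Section 5 we replace branch points by unramified discs, using an analogue in equal characteristic of Raynaud's degeneration argument. On a general curve no single $P_x$ need generate the kernel under conjugation by the kernel; Section 6 overcomes this with subnormal subgroups. We use Raynaud's theorem, but not the classification of finite simple groups.

\section{Patching along circles}

This section sets up the patching and proves the approximation results that we need for $p$-groups.

\subsection{Covers of regions}

\begin{Notation}
Groups denoted by capital letters are finite, ``Sylow'' refers to the prime $p$, and $p'$ means ``of order prime to $p$''. We write $\gen{P^G}$ for the normal closure of $P$, and $O_\ell(G)$ for the largest normal $\ell$-subgroup.

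An {\bf $H$-torsor} over a field $F$ is given by a continuous homomorphism $\Gal(F)\to H$, up to conjugation. If $H\le G$, we also regard it as a $G$-torsor {\bf with values in $H$}. If $M\lhd H$, a {\bf lift} of an $H/M$-torsor is an $H$-torsor together with an identification of its quotient with the given torsor. Thus lifts are homomorphisms up to conjugation by $M$, and isomorphisms of lifts respect the identifications. Two lifts of one torsor are {\bf congruent modulo $M$}.

If $M_1,M_2\lhd H$, an $H/M_1$-torsor and an $H/M_2$-torsor that are identified modulo $M_1M_2$ have a fibre product, which is an $H/(M_1\cap M_2)$-torsor. If $\Gal(F)$ is projective, they therefore have a {\bf common lift} to $H$.
\end{Notation}

\begin{Setup}
Let $\F=\bar\F_p$ and let $K$ be the completed algebraic closure of $\F((t))$. We view curves over $K$ as Berkovich spaces, and $z$ is the coordinate on $\PP^1$. A {\bf disc} is a closed disc in $\A^1$ whose radius is not in $|K^\times|$. Its boundary is a single point of type 3, which we call a {\bf circle}. The complement of its interior is a {\bf disc at infinity}. A {\bf region} is obtained from a disc by removing the interiors of finitely many disjoint smaller discs. It has one {\bf outer} circle and finitely many {\bf inner} ones, and it is an {\bf annulus} if there is exactly one inner circle.

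A {\bf $G$-cover} $\psi$ of a connected affinoid or projective curve $W$ is a $G$-torsor over the field $\cM(W)$ of meromorphic functions. It need not be connected. The words {\bf branch point} and {\bf unramified} refer to $K$-points. For a point $\xi$ let $F_\xi$ be the completion of $\cM(W)$ at $\xi$ (a field of Laurent series if $\xi$ is a $K$-point), and let $\psi_\xi$ be the induced torsor. We call $\xi$ {\bf wild} if the inertia group of $\psi_\xi$ has order divisible by $p$.

Fix compatible roots of unity in $\F$. For a $p'$-element $c$ of order $m$, let $\kappa_c$ be the $\gen c$-cover $y^m=z$ on which $c$ acts by the chosen $m$-th root of unity.
\end{Setup}

\begin{Remark}\label{facts}
We use the following standard facts; see \cite[\S\S2--3]{Ber} for the local ones.
\begin{enumerate}
\item[(a)] Torsors over $F_\xi$, and isomorphisms between them, extend to a neighbourhood of $\xi$. So near $\xi$ a cover has values in its decomposition group at $\xi$. The neighbourhoods bounded by circles form a basis.
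\item[(b)] If $\xi$ is a circle or a $K$-point, then $\Gal(F_\xi)$ is a semidirect product of a normal free pro-$p$ group with $\prod_{\ell\ne p}\Z_\ell$, hence projective. A torsor on a circle around $0$ has values in a group $Q\rtimes\gen c$, with $Q$ a $p$-group, and is $\kappa_c$ modulo $Q$.
\item[(c)] If $\xi$ is wild, so are all circles close to $\xi$ on a given segment issuing from $\xi$, because inertia fixes the tangent directions.
\item[(d)] Let $\chi$ be a cover defined over $\F$, let $b\in\PP^1(\F)$, and let $\xi$ be a circle between $b$ and the Gauss point. Then $F_\xi$ contains the completion of $\F(z)$ at $b$ and is linearly disjoint from its finite extensions. So $\chi_\xi$ is the torsor of $\chi$ at $b$.
\item[(e)] A cover of projective curves over $K$, with finitely many isomorphisms of local torsors at $K$-points, is defined over a finitely generated algebra over any given algebraically closed subfield. Specializing at a general point preserves connectedness, inertia groups and these isomorphisms.
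\end{enumerate}
We also use three theorems. Every quasi-$p$ group is the group of a connected unramified cover of $\A^1_\F$ \cite{Ray}. Every $H$-torsor over $K((1/z))$ comes from an $H$-cover of $\PP^1$ that is unramified outside $\{0,\infty\}$ and tame at $0$ \cite[Theorem 1.4.1]{Katz}. The group $\Gal(K(z))$ and the fundamental groups of smooth affine curves over $K$ are projective \cite{Se90}.
\end{Remark}

\begin{Lemma}\label{patch}
Let $W_1,W_2$ be connected affinoid domains of a smooth projective curve that meet in one point $\xi$, of type $3$. Giving a $G$-cover of $W_1\cup W_2$ is equivalent to giving $G$-covers of $W_1$ and $W_2$ and an isomorphism between them over $F_\xi$.
\end{Lemma}

\begin{proof}
On $\PP^1$, splitting a Laurent series gives $F_\xi=\cO(W_1)+\cO(W_2)$ with no increase of norms. Successive approximation factors the matrices close to the identity, and the density of $K(z)$ then gives
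$$\GL_n(F_\xi)=\GL_n(\cM(W_1))\cdot\GL_n(\cM(W_2)),$$
as in \cite[\S3]{FP}. For an arbitrary curve this factorization is proved in \cite[\S1]{Meh}. Since $\cM(W_1)\cap\cM(W_2)=\cM(W_1\cup W_2)$, the claim follows from \cite[Proposition 2.1 and Theorem 7.1]{HH}.
\end{proof}

We shall patch covers and lifts by this lemma without further comment.

\subsection{Lifting through $p$-groups}

\begin{Lemma}\label{lift}
Let $Q$ be a normal $p$-subgroup of $H$, let $A$ be a domain of characteristic $p$, and let $A\to\prod_iF_i$ be a homomorphism with dense image in a finite product of complete valued fields. Then every $H/Q$-torsor over $A$ has a lift that induces prescribed lifts over the $F_i$.
\end{Lemma}

\begin{proof}
By induction we may assume that $Q=V$ is elementary abelian. The given torsor makes $V$ an \'etale sheaf, and $V\otimes_{\F_p}\cO$ corresponds to a finitely generated projective $A$-module $\mathcal V$. The Artin--Schreier sequence, with $\wp={\rm Frob}-1$, gives $H^2(A,V)=0$ and $H^1(A,V)=\mathcal V/\wp\mathcal V$, and likewise over each $F_i$. So lifts exist, and $H^1$ acts simply transitively on them. The subgroup $\wp(\mathcal V\otimes F_i)$ is open, since Frobenius contracts near $0$. As $\mathcal V$ is dense in $\prod_i\mathcal V\otimes F_i$, the map $H^1(A,V)\to\prod_iH^1(F_i,V)$ is surjective.
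\end{proof}

\begin{Corollary}\label{plift}
Let $Q$ be a normal $p$-subgroup of $H$.
\begin{enumerate}
\item[(a)] An $H/Q$-cover of a region or of $\PP^1$ has a lift that is prescribed on finitely many circles.
\item[(b)] An unramified $H/Q$-cover of a region has an unramified lift that is prescribed on the inner circles.
\item[(c)] An $H/Q$-cover of a disc at infinity, unramified outside $\infty$, has a lift with the same property that is prescribed on the boundary.
\item[(d)] Every $H$-torsor on a circle extends to an $H$-cover of $\PP^1$.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (a) take $A=\cM(W)$ and use weak approximation. For (b) take $A=\cO(W)$. It contains all polar parts at the centres of the removed discs $D_i$, and polynomials are dense in $\prod_i\cO(D_i)$ by Runge's theorem. For (c) take $A=\cO(W)[z]$, which contains the Laurent polynomials if the removed disc is centred at $0$. For (d) apply (a) to $\kappa_c$, using Remark \ref{facts}(b).
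\end{proof}

In (b) nothing is said about the outer circle. The next result, our counterpart of the division in \cite[\S2.2]{FP}, controls that circle too, up to a subgroup of $Q$.

\begin{Proposition}\label{oneplace}
Let $Q$ be a normal $p$-subgroup of $H$ and let $R\lhd Q$ satisfy $Q=\gen{R^H}$. Let $\bar\psi$ be a connected $H/Q$-cover of $\PP^1$ defined over $\F$. Let $W$ be obtained from a disc of radius $>1$ around $0$ by removing discs of radius $<1$ around the finite branch points. Let $\xi_0$ be its outer circle and $\xi_1,\dots,\xi_n$ the inner ones. For $0\le i\le n$ let $\phi_i$ be a lift of $\bar\psi_{\xi_i}$, and suppose that $\phi_0$ has values in $N_H(R)$.

Then $\bar\psi$ has an unramified lift on $W$ that induces $\phi_1,\dots,\phi_n$ and, on $\xi_0$, an $N_H(R)$-torsor congruent to $\phi_0$ modulo $R$.
\end{Proposition}

\begin{proof}
We use induction on $|Q|$ and assume $Q\ne1$. Let $V_0$ be the $p$-torsion of $R\cap Z(Q)$, which is non-trivial, and put $V=\gen{V_0^H}$. This is an elementary abelian central subgroup of $Q$. Let $\psi'$ be a solution for $H/V$ and $RV/V$. Replacing $\phi_0$ by a common lift of $\phi_0$ modulo $R$ and $\psi'_{\xi_0}$, we may assume that every $\phi_i$ lifts $\psi'$. Choose an unramified lift of $\psi'$ to $H$. It differs from $\phi_i$ by a class $\alpha_i\in H^1(F_{\xi_i},V)$. We need a class in $H^1(\cO(W),V)$ that restricts to $\alpha_i$ for $i\ge1$, and to $\alpha_0$ modulo the image of $H^1(F_{\xi_0},V_0)$.

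Let $\pi\colon Y\to\PP^1$ be the connected subcover of $\bar\psi$ belonging to $N_H(R)$. Then $V_0$ is a sheaf on $\pi^{-1}(W)$, and summation over conjugates gives a surjection $\pi_*V_0\to V$. By Remark \ref{facts}(b), each $\alpha_i$ comes from $\prod_{\eta\mid\xi_i}H^1(F_\eta,V_0)$. Since $\phi_0$ normalizes $R$, there is a point $\eta_0$ of degree one above $\xi_0$ whose factor maps to $V$ by the inclusion of $V_0$. By Lemma \ref{lift} it is enough to show that $\cO(\pi^{-1}(W))$ is dense in $\prod_{\eta\ne\eta_0}F_\eta$, where $\eta$ runs over the points above $\xi_0,\dots,\xi_n$.

By Remark \ref{facts}(d), these points $\eta$ correspond to distinct points $y_\eta\in Y(\F)$, and $\eta$ induces the $y_\eta$-adic topology on $\F(Y)$. Apply strong approximation in $\F(Y)$, leaving $y_{\eta_0}$ free. It shows that the closure of $\cO(\pi^{-1}(W))$ contains the product of the completions of $\F(Y)$ at the other $y_\eta$. The $K$-span of this product is dense.
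\end{proof}

The following way of enlarging inertia is a form of a result of Harbater \cite{Ha03}.

\begin{Lemma}\label{enlarge}
Let $P$ be a normal $p$-subgroup of $I$, and let $\psi$ be an $I$-cover near $\infty$ whose inertia group at $\infty$ maps onto $I/P$. On every sufficiently small disc at infinity there is a cover congruent to $\psi$ modulo $P$ that agrees with $\psi$ on the boundary, is unramified outside $\infty$, and has inertia group $I$ at $\infty$.
\end{Lemma}

\begin{proof}
By \cite{Katz} we may assume that $\psi$ is a cover of $\PP^1$, unramified outside $\{0,\infty\}$ and tame at $0$. Let $D$ be a disc around $0$, and let $D'$ be a disc outside $D$ on which $\psi$ is trivial. By Corollary \ref{plift}(b),(c) there is a cover $\psi'$ of $\PP^1$, congruent to $\psi$ modulo $P$ and unramified outside $\{0,\infty\}$, that equals $\psi$ on $D$ and is induced from a connected $P$-cover on $D'$. Thus $\psi'$ is connected. Let $Q$ be the Sylow subgroup of $I$, which is normal. The quotient of $\psi'$ by $Q$ is a Kummer cover, hence a projective line. Over this line $\psi'$ is a connected $Q$-cover branched only at $\infty$, so it is totally ramified there.
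\end{proof}

\section{Changing a cover along an annulus}

Here we pass from $p$-groups to arbitrary kernels. We first deform a cover so that its wild branch points are joined by wild paths.

Let $0$ be a wild branch point with ramification index $e$. At a point above it choose a parameter $w$ with $z=w^e+\cdots$, and write $dz/dw=\beta w^d+\cdots$ with $\beta\ne0$. Then $d\ge e$, and $\beta$ is well defined up to a root of unity. Replacing $z$ by $\mu z$ multiplies $\beta$ by $\mu^{-(d+1-e)/e}$. At other wild branch points we define $\beta$ using $z-a$ or $1/z$.

\begin{Lemma}\label{disc}
Let $\psi$ be a $G$-cover of $\PP^1$ whose Gauss point is not wild. Then its reduction is unramified outside the reductions of the branch points. If $0$ is wild and is the only branch point in the open unit disc, then $|\beta|\ge1$.
\end{Lemma}

\begin{proof}
Let $\mathcal B$ be the ring of functions bounded by $1$ on the preimage of the closed unit disc. It is finite over $\cO_K\gen z$ \cite[\S6.4]{BGR}, and free because its reduction is torsion free over $\F[z]$. Its discriminant $\delta$ has Gauss norm $1$ and vanishes only at branch points. This proves the first claim. It also shows, in the situation of the second, that the lowest coefficient $\delta_0$ of $\delta$ is a unit.

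Choose a parameter $w_y$ as above at each point $y$ over $0$. The elements $w_y^i$ with $0\le i<e$ form a basis of $\prod_yK[[w_y]]$ over $K[[z]]$. The lowest coefficient of its discriminant has absolute value $|\beta|^{|G|}$. Choose a basis of $\mathcal B$ adapted to the filtration of $\mathcal B/z\mathcal B$ by the order of vanishing along the fibre. If $f\in\mathcal B$ vanishes to order at least $i$ at every $y$, then $f^e/z^i\in\mathcal B$ by the maximum principle. So the coefficient of $w_y^i$ in $f$ is integral. Hence, modulo $z$, the matrix expressing the second basis in the first is block triangular with integral diagonal blocks. This gives $1=|\delta_0|\le|\beta|^{|G|}$.
\end{proof}

\begin{Proposition}\label{degen}
Let $\psi$ be a $G$-cover of $\PP^1$ that is wild at $\infty$. There is a cover whose branch points correspond bijectively to those of $\psi$, with $\infty$ corresponding to $\infty$, that has the same inertia groups and the same local torsors modulo wild inertia, and for which:
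\begin{enumerate}
\item[(i)] the branch points have distinct reductions in $\PP^1(\F)$;
\item[(ii)] the closed segment from each wild branch point to the Gauss point consists of wild points.
\end{enumerate}
\end{Proposition}

\begin{proof}
Take a small disc around a branch point and an affine map $\alpha$ close to the identity. By Krasner's lemma $\psi$ and $\alpha^*\psi$ agree on the boundary, so we may replace $\psi$ by $\alpha^*\psi$ inside. In this way the finite branch points $a_i$ and the invariants $\beta_j$ of all wild branch points can be varied independently in small open sets. So we may assume that they are algebraically independent over $\F$.

An abstract automorphism of $K/\F$ carries them to any other algebraically independent tuple, and such tuples are dense. Applying one to the cover, we achieve (i) and $|\beta_j|<1$ for all $j$. Let $a$ be a wild branch point. Rescaling a disc of radius at most $1$ around $a$ to the unit disc does not increase $|\beta|$. So by Lemma \ref{disc} all points of type 2 on the segment are wild. By Remark \ref{facts}(a), so are the circles.
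\end{proof}

\begin{Lemma}\label{tube}
Suppose that $p$ divides $|G|$ and let $c\in G$ be a $p'$-element. There is a $G$-cover of $\PP^1$ defined over $\F$ that is unramified outside $\{0,\infty\}$, isomorphic to $\kappa_c$ at $0$, and wild at $\infty$.
\end{Lemma}

\begin{proof}
We may assume $c\ne1$. Patch the cover $y^m=z/(z-t)$ with the cover $y^p-y=z$ along a circle of radius between $|t|$ and $1$, where both are trivial. Apply Proposition \ref{degen} and translate, so that the torsor at $0$ is $\kappa_c$. Let $r\le1$ be maximal such that the torsor is $\kappa_c$ on all circles of radius less than $r$ around $0$. The point $\zeta$ of radius $r$ is not wild, by Remark \ref{facts}(c), so $r<1$. By maximality it is not a circle. Rescale so that it becomes the Gauss point, and let $\chi$ be the reduction, which agrees with our cover near $\zeta$. It is $\kappa_c$ at $0$, and unramified outside $\{0,\infty\}$ by Lemma \ref{disc}. If it were tame at $\infty$, it would be $\kappa_c$, against the maximality of $r$.
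\end{proof}

\begin{Proposition}\label{change}
Let $M\lhd H$, and let $\psi$ be an unramified $H$-cover of an annulus $W$ with outer circle $\xi$. Consider lifts $\psi'$ on $W$ of $\psi$ modulo $M$ that agree with $\psi$ on the inner circle.
\begin{enumerate}
\item[(a)] There is an unramified $\psi'$ such that $\psi'_\xi$ normalizes a Sylow subgroup of $M$.
\item[(b)] For every $\phi$ congruent to $\psi_\xi$ modulo $M$ there is a $\psi'$, possibly ramified, with $\psi'_\xi\cong\phi$.
\end{enumerate}
\end{Proposition}

\begin{proof}
At any stage we may shrink $W$ towards $\xi$, keeping $\psi$ on the rest. After a change of coordinate we may thus assume that $\psi$ has values in $Q\rtimes\gen c$ and is $\kappa_c$ modulo the $p$-group $Q$. We may also assume that $W$ is centred at $0$ and that its two radii lie on either side of $1$.

\Part{A}{A splice} Let $M_1\le N_M(Q)$ be normalized by $Q\gen c$, and put $E=M_1Q\gen c$. Let $\chi$ be an $E/Q$-cover over $\F$ that is $\kappa_c$ at $0$ and is $\kappa_c$ modulo $M_1Q$. On the inner circle $\chi$ is isomorphic to $\psi$ modulo $Q$. The induced isomorphism modulo $M_1Q$ extends to $W$, because $E/M_1Q$ is abelian. Form the fibre product of $\chi$ with $\psi$ modulo $M_1$. This is an $E/(M_1\cap Q)$-cover of $W$ that agrees with $\psi$ on the inner circle, and its only branch points are those of $\chi$.

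\Part{B}{Proof of {\rm(a)}} If $Q\cap M$ is a Sylow subgroup of $M$, we are done. Otherwise take $M_1=N_M(Q)$; then $p$ divides $|E/Q|$. Splice in the cover $\chi$ of Lemma \ref{tube}, and lift through $M_1\cap Q$ by Corollary \ref{plift}(b). On $\xi$ the result has values in $Q'\rtimes\gen{c'}$, where $Q'\supsetneq Q$ is the preimage of the wild inertia group of $\chi$ at $\infty$. Repeat with $Q'$ in place of $Q$. The process ends because $|Q|$ grows.

\Part{C}{Proof of {\rm(b)} for a $p'$-group $M$} Take for $Q$ the wild inertia group of $\psi_\xi$. By the Schur--Zassenhaus theorem we may assume that $\phi$ and $\psi_\xi$ agree on wild inertia. Let $c$ and $c'$ be the values of $\psi_\xi$ and $\phi$ on the chosen generator of a tame complement. Then $c'c^{-1}$ lies in $M_1=C_M(Q)$, and $E/Q$ is a $p'$-group. The prime-to-$p$ fundamental group of $\PP^1\setminus\{0,1,\infty\}$ has the same presentation as over $\mathbb C$ \cite[XIII, 2.12]{SGA1}. So there is a $\chi$ as in Part A that is $\kappa_{c'}$ at $\infty$ and is also branched at $1$. Splice it in, noting that $M_1\cap Q=1$. On $\xi$ the result agrees with $\phi$ modulo $M_1$ and modulo $Q$. Composing the second isomorphism with a power of the automorphism $c'$ makes the two compatible, so the result is $\phi$.

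\Part{D}{Proof of {\rm(b)} in general} We may assume that $\phi$ extends to an unramified lift on $W$. Let $S$ be a Sylow subgroup of $M$ and $\xi_1$ a concentric circle inside $W$. By (a), change $\psi$ inside $\xi_1$ so that it has values in $N_H(S)$ on $\xi_1$. This $N_H(S)$-lift continues to a slightly larger circle $\xi_2$. By (a) with the ends exchanged, change $\phi$ between $\xi$ and $\xi_2$ so that it has values in $N_H(S)$ on $\xi_2$. It remains to join the two between $\xi_1$ and $\xi_2$. Do this modulo $S$ by Part C, and lift by Corollary \ref{plift}(a).
\end{proof}

\section{Splitting branch points}

Over $\mathbb C$, a branch point with monodromy $ab$ splits into two with monodromies $a$ and $b$. This section provides a substitute in characteristic $p$.

\begin{Theorem}\label{split}
Let $\mathcal A$ be a non-empty family of subgroups of $G$, stable under conjugation, and let $N$ be the group that it generates. Every $N$-torsor on the boundary of a disc extends to a $G$-cover of the disc in which the inertia group of each branch point lies in a member of $\mathcal A$.
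\end{Theorem}

\begin{proof}
Call a cover {\em allowed} if its inertia groups are as in the statement. Call $E\le G$ {\em good} if every $E$-torsor on the boundary of every disc extends to an allowed cover. Call an element good if it generates a good group. Subgroups and conjugates of good groups are good, and so are the members of $\mathcal A$, by Corollary \ref{plift}(d). A branch point with good inertia group can be replaced by allowed ones inside an arbitrarily small disc.

\Part{A}{Extensions} Suppose that $E_0\lhd E$ is good, and that every $E/E_0$-torsor on a circle has a lift that extends to an allowed cover of the disc. Then $E$ is good. Indeed, by Proposition \ref{change}(b) we reach any other lift at the cost of branch points with inertia in $E_0$. By Remark \ref{facts}(b) it follows that $E_0E_1$ is good whenever $E_0$ and $E_1$ are good and $E_1$ normalizes $E_0$. Hence a solvable group is good if all its elements are. Torsors on circles have solvable image, so it remains to show that a product of good elements is good.

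\Part{B}{Circles} {\em If the branch points of a cover $\psi$ of $\PP^1$ have good inertia groups, then its decomposition group $Q\rtimes\gen c$ at any circle is good.}

We may assume that $\psi$ is allowed. Then so are its pullbacks by non-constant rational functions and its conjugates by automorphisms of $K$. Over a thin open annulus around the circle, a component of the cover is an annulus. The $p$-group $Q$ acts trivially on the residue curves along its skeleton. So $Q$ is the stabilizer of an open disc in the cover, and acts freely on the $K$-points of this disc.

Fix such a point $y$. Let $D_1\subset\dots\subset D_s$ be the closed balls around $y$ whose radii are the non-zero distances $|gy-y|$, $g\in Q$. Let $E_i$ be the stabilizer of $D_i$, so that $E_s=Q$, and put $E_0=1$. The group $E_i$ acts on the reduction of $D_i$ by translations, with kernel $E_{i-1}$. Choose the coordinate so that $D_i/E_i$ is $|z|\le1$. There $\psi$ has values in $E_i$, and modulo $E_{i-1}$ it is the cover $L(u)=z$, for a separable additive polynomial $L\in\F[u]$ with kernel $E_i/E_{i-1}$. The same holds on $|z|\le r$ for some $r>1$. Applying the automorphism $a\mapsto a^q$ of $K$, where $\ker L\subseteq\F_q$, replaces $r$ by $r^q$. So $r$ can be made arbitrarily large.

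Every $E_i/E_{i-1}$-torsor on a circle has the form $L(u)=f$, and by density we may take $f\in K(z)$ non-constant. For large $r$, the allowed cover $f^*\psi$ induces a lift of it to $E_i$. By Part A and induction on $i$, the group $Q$ is good. Finally, $\psi$ is $\kappa_c$ modulo $Q$ on the annulus. Pulling back by suitable maps $az^n$ produces every $\gen c$-torsor on every circle around $0$. So $Q\rtimes\gen c$ is good, by Part A.

\Part{C}{Specialization} Let a subgroup of $G$ act on a semistable curve over $\cO_K$. Suppose that for each component $Y$ of the normalized generic fibre, with stabilizer $E$, the kernel $E_0$ of the action on $Y$ is a $p$-group and $Y/E\cong\PP^1$. {\em If all elements with a fixed point on the generic fibre are good, then the same holds for the special fibre.}

Let $g$ fix a closed point of the special fibre. If this point is the specialization of a node, then $g$ fixes that node. Otherwise its formal fibre is an open disc or annulus in some $Y$, stable under $g$. If $g$ exchanges the ends of an annulus with coordinate $w$, then the Newton polygon of $g(w)-w$ shows that $g$ fixes a $K$-point. In the other cases $g$ fixes a point of type 3. Lift $Y\to\PP^1$ to an $E$-cover by Corollary \ref{plift}(a). Its inertia groups at branch points, and $E_0$, are solvable and consist of elements with fixed points, so they are good. By Part B, its decomposition group $E_1$ above the point of type 3 is good. Hence $g\in E_0E_1$ is good.

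\Part{D}{A Hurwitz curve} Let $a,b\ne1$ be good. Consider the complex $\gen{a,b}$-cover with four branch points and branch cycles $(a^{-1},a,b,b^{-1})$, marked by the fibres over these points. Varying the cross-ratio gives a family over a connected curve defined over a number field. After a finite base change, the family extends to a family of stable marked curves over a normal projective model $\mathcal C$ over the integers of a $p$-adic field \cite[2.24]{dJ}. The group action extends too, since automorphism schemes of stable curves are finite and unramified. We take the generic fibre of $\mathcal C$ geometrically connected. Then the geometric special fibre $\mathcal C_\F$ is connected, by Zariski's theorem.

Call a point of $\mathcal C_\F$ good if every element with a fixed point on the geometric fibre above it is good. Having a fixed point is a closed condition, so the good points form an open set. The fibres are stable reductions of Galois covers of $\PP^1$, so they satisfy the hypotheses of Part C \cite[\S6.3]{Ray}. Apply Part C to the completed local rings of the normalized components of $\mathcal C_\F$. It shows that the set of good points is stable under specialization. Hence this set is empty or all of $\mathcal C_\F$.

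When the first two branch points collide in characteristic $0$, the nodes of the limit curve have trivial stabilizers, and its components have stabilizers conjugate to $\gen a$ or $\gen b$. An element with a fixed point on the reduction of this curve stabilizes one of these nodes or components. So this reduction is a good point. When the middle two branch points collide, a conjugate of $ab$ fixes a node, hence a point of the reduction. Therefore $ab$ is good.
\end{proof}

\section{Removing branch points}

We now produce the unramified patches that take the place of unwanted branch points.

\subsection{Removable subgroups}

\begin{Definition}
A $G$-torsor on the boundary of a disc is {\bf fillable} if it extends to an unramified $G$-cover of the disc. Let $P\le G$ be a $p$-group. A group $E$ with $P\le E\le N_G(P)$ is {\bf removable} if every $E/P$-torsor on every circle has a fillable lift to $E$. Let $\rho_G(P)$ be the subgroup generated by the removable groups. It is normal in $N_G(P)$.
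\end{Definition}

In this subsection $G$ is a normal subgroup of a group $\tG$, possibly equal to it.

\begin{Lemma}\label{removal}
The group $\rho_G(P)$ is removable. Let $\bar\psi$ be an $N_{\tG}(P)/P$-cover of a region $W$ whose branch points have inertia in $\rho_G(P)/P$. Then there is an unramified $\tG$-cover of $W$, congruent to $\bar\psi$ modulo $G$, that induces prescribed lifts of $\bar\psi$ on the inner circles and some lift of $\bar\psi$ on the outer circle.
\end{Lemma}

\begin{proof}
Suppose first that each inertia group lies in $E/P$ for a removable $E$. Cut out small discs around the branch points, over which $\bar\psi$ is trivial modulo $G$. Choose fillable lifts on their boundaries. Lift $\bar\psi$ on the remaining region by Corollary \ref{plift}(b), and patch in the fillings. This proves the second claim in this case. Together with Theorem \ref{split} for $N_G(P)/P$, it shows that $\rho_G(P)$ is removable. So the case treated is the general one.
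\end{proof}

\begin{Corollary}\label{move}
Let $P\le M\lhd H\le N_{\tG}(P)$ with $M\le\rho_G(P)$. Let $\psi$ be an unramified $\tG$-cover of an annulus, with values in $H$ on the outer circle $\xi$, and let $\phi$ be congruent to $\psi_\xi$ modulo $M$. Then:
\begin{enumerate}
\item[$(*)$] there is an unramified cover $\psi'$ of the annulus, congruent to $\psi$ modulo $G$ and agreeing with it on the inner circle, such that $\psi'_\xi$ has values in $N_{\tG}(P)$ and is congruent to $\phi$ modulo $P$.
\end{enumerate}
In particular, for $\tG=G$, an $H$-torsor that is congruent to a fillable one modulo $M$ is congruent to a fillable one modulo $P$.
\end{Corollary}

\begin{proof}
On a thin annulus next to $\xi$ apply Proposition \ref{change}(b), and then Lemma \ref{removal}.
\end{proof}

\begin{Lemma}\label{tame}
Let $c\in N_G(P)$ be a $p'$-element. If on one circle around $0$ the torsor $\kappa_c$ is congruent modulo $P$ to a fillable torsor, then $c\in\rho_G(P)$.
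\end{Lemma}

\begin{proof}
By Corollary \ref{plift}(c), the filling extends to an unramified cover of $\A^1$ that is $\kappa_c$ modulo $P$ on all large circles. Its pullbacks by $az^n$, with $n\ge1$ and $|a|$ large, show that $P\gen c$ is removable.
\end{proof}

\begin{Proposition}\label{descend}
Suppose that $\rho_G(Q)=N_G(Q)$ for every $p$-subgroup $Q\ge P$ of $G$.
\begin{enumerate}
\item[(a)] Assertion $(*)$ holds for every unramified $\tG$-cover $\psi$ of an annulus and every $N_{\tG}(P)$-torsor $\phi$ congruent to $\psi_\xi$ modulo $G$.
\item[(b)] If $G$ is quasi-$p$, some disc has a connected unramified $G$-cover with values in $P$ on the boundary. Moreover, $\A^1_\F$ has a connected unramified $G$-cover with inertia in $P$ at $\infty$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(a) Put $H=N_{\tG}(P)$ and $M=N_G(P)$. By Corollary \ref{move} it suffices to reach an $H$-torsor congruent to $\phi$ modulo $M$. If $P$ is a Sylow subgroup of $G$, Proposition \ref{change}(a) does this. Otherwise let $Q\supsetneq P$ be a Sylow subgroup of $M$. Then $H=M\cdot N_H(Q)$, so $\phi$ is congruent modulo $M$ to an $N_H(Q)$-torsor $\phi_1$. By descending induction on $P$ we can reach $\phi_1$ modulo $Q$.

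(b) Apply (a) to Raynaud's cover, on an annulus outside the unit disc, with $\phi$ trivial. For the second claim use Corollary \ref{plift}(c) and Remark \ref{facts}(e).
\end{proof}

\subsection{The whole normalizer is removable}

A $p$-subgroup $P$ is {\em weakly closed} if no Sylow subgroup contains two conjugates of $P$. Call the conjugates of elements of $P$ {\em $P$-elements}. Then $P$ is {\em strongly closed} if it contains all $P$-elements of a Sylow subgroup above it. The next lemma is known from the theory of fusion; we include a direct proof.

\begin{Lemma}\label{transfer}
If $P$ is strongly closed and $G=\gen{P^G}$, then $N_G(P)$ is generated by $P$ and $p'$-elements.
\end{Lemma}

\begin{proof}
Otherwise there is a non-zero homomorphism $\chi\colon N_G(P)\to\Z/p$ that kills $P$. Let $S\ge P$ be a Sylow subgroup. On $S$, the corestriction of $\chi$ to $G$ is the sum of $\chi|_S$ and of corestrictions of conjugates $\chi^g$ from groups $S_g=S\cap N_G(P^g)$ with $P^g\ne P$. Here $P\not\le S_g$, and $\chi^g$ kills $P\cap S_g\le P^g$. So $\chi^g$ extends to the larger group $PS_g$, and its corestriction vanishes. We obtain a non-zero homomorphism on $G$ that kills $P$, a contradiction.
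\end{proof}

The {\em subnormal closure} of $R\le H$ is the last term $M$ of the series $H_0=H$, $H_{i+1}=\gen{R^{H_i}}$. It satisfies $M=\gen{R^M}$ and is normalized by $N_H(R)$. A Sylow subgroup meets every subnormal subgroup in a Sylow subgroup. See \cite{Is} for subnormality.

\begin{Theorem}\label{whole}
If $P$ is a $p$-subgroup of $G$ with $G=\gen{P^G}$, then $\rho_G(P)=N_G(P)$.
\end{Theorem}

\begin{proof}
Take a counterexample with $|G|$ minimal and then $|P|$ maximal. Clearly $P\ne1$. We drop the index $G$ from $\rho_G$ and $N_G$.

\Part{A}{$P$ is a Sylow subgroup of $\rho(P)$} Let $Q\supsetneq P$ be a Sylow subgroup of $\rho(P)$, and put $H=N(P)\cap N(Q)$. By maximality every $H$-torsor on a circle is congruent modulo $Q$ to a fillable one. By Corollary \ref{move}, $H\le\rho(P)$. The Frattini argument gives $N(P)=\rho(P)H=\rho(P)$, a contradiction. So no $p$-group properly containing $P$ is removable.

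\Part{B}{$P$ is weakly closed} Suppose not. Then there are a $p$-group $S_1\rhd P$ and an element $w\in N(S_1)\setminus N(P)$. Indeed, if $P$ is not normal in some Sylow subgroup $S\ge P$, take $S_1=N_S(P)$. Otherwise take for $S_1$ a Sylow subgroup containing $P$, and use Burnside's lemma that conjugate normal subgroups of $S_1$ are conjugate in $N(S_1)$.

Put $Q=\gen{P^{\gen w}}\supsetneq P$ and $H=Q\gen w$. Choose a connected cover over $\F$ with the cyclic group $H/Q$, unramified at $\infty$. Apply Proposition \ref{oneplace} with $R=P$. By maximality of $P$ we may take $\phi_1,\dots,\phi_n$ fillable, and $\phi_0$ may be any $Q$-torsor. So $\phi_0$ is congruent modulo $P$ to a fillable torsor. Every circle is equivalent under an affine map to such a $\xi_0$. Hence $Q$ is removable, against Part A.

Consequently each Sylow subgroup contains exactly one conjugate of $P$, and normalizes it.

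\Part{C}{$P\cap O_p(G)=1$} Put $R=P\cap O_p(G)$ and $Q=\gen{R^G}$, and suppose $Q\ne1$. Unramified $G/Q$-covers of a disc lift to unramified $G$-covers. So if $Q\le P$, the theorem for $G/Q$ implies the theorem for $G$. Hence $Q\not\le P$. Since $Q$ normalizes $P$, we have $PQ/R=P/R\times Q/R$. By minimality and Proposition \ref{descend}(b), $\A^1_\F$ has a connected unramified $G/Q$-cover with inertia in $PQ/Q$ at $\infty$. Apply Proposition \ref{oneplace} to it, with $H=G$. The lift $\phi_0$ has values in $PQ$, and its image in $PQ/P\cong Q/R$ may be chosen freely. So $PQ$ is removable, against Part A.

\Part{D}{$P$ is strongly closed} Otherwise some $p$-group $Q$ normalizes two conjugates $P',P''$ with $Q\cap P'\ne Q\cap P''$. Take $|Q|$ maximal; then $Q$ is not a Sylow subgroup. For a larger $p$-group $Q'$, let $Q'^\circ$ be its common intersection with the conjugates of $P$ that it normalizes. This subgroup is normalized by $N(Q')$. Let $S_1$ be a Sylow subgroup of $H=N(Q)$, let $P_1$ be a conjugate of $P$ normalized by $S_1$, and put $R=S_1\cap P_1=N_{P_1}(Q)$.

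Every conjugate of $P$ normalized by $Q$ is normalized by a larger $p$-subgroup of $H$. So it meets $Q$ in an $H$-conjugate of $Q\cap R$. Therefore $H_0=N_H(Q\cap R)$ is a proper subgroup of $H$. In particular $Q\cap P_1\ne1$, so $H\ne G$ by Part C. Also $R\not\le Q$: otherwise $P_1\le Q$, and $Q$ would normalize only one conjugate of $P$.

Let $M$ be the subnormal closure of $R$ in $H$. By minimality $S_1\cap M\le\rho_M(R)$. So the $p$-group $(S_1\cap M)P_1$ is removable with respect to $P_1$. By Part A, $S_1\cap M=R$. Thus $R$ is a Sylow subgroup of $M$, so $Q\cap R=Q\cap M$ and $MQ\le H_0$.

Take a series $MQ=M_0\lhd M_1\lhd\dots\lhd M_n=H$. The Sylow subgroup $Q_i=S_1\cap M_i$ of $M_i$ properly contains $Q$, so $N_H(Q_i)$ normalizes $Q\cap Q_i^\circ=Q\cap R$. By the Frattini argument $M_{i+1}\le M_iN_H(Q_i)$. Inductively $H\le H_0$, a contradiction.

By Lemma \ref{transfer} we can now fix a $p'$-element $c\in N(P)\setminus\rho(P)$.

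\Part{E}{$O_p(G)=1$} The group $Z=O_p(G)$ centralizes $P$, by Parts B and C, so it is central. Suppose $Z\ne1$. By minimality and Corollary \ref{plift}(b),(c), $\A^1$ has an unramified $G$-cover whose torsor at $\infty$ has values in $Z\times P\gen c$ and is $\kappa_c$ modulo $ZP$. The $Z$-component of this torsor extends to an unramified $Z$-cover of $\A^1$ \cite{Katz}. Twist by its inverse. Then Lemma \ref{tame} gives $c\in\rho(P)$, a contradiction.

\Part{F}{Null torsors} Put $\Gamma=N(P)/\rho(P)$. Call a $\Gamma$-torsor on a circle {\em null} if it is the image of a fillable $N(P)$-torsor. By Corollary \ref{move}, each of its lifts to $N(P)/P$ then has a fillable lift. This has two consequences.
\begin{enumerate}
\item[(N1)] If $\kappa_\gamma$ is null, then $\gamma=1$. This follows from Lemma \ref{tame}.
\item[(N2)] If an unramified $\Gamma$-cover of a region is null on the inner circles, then it is null on the outer circle. To see this, extend it to $\PP^1$ by Corollary \ref{plift}(d), lift it to $N(P)/P$ by projectivity, and apply Lemma \ref{removal} on the region.
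\end{enumerate}

\Part{G}{Homomorphisms to $\Gamma$} Let $\mathcal H$ be the set of proper subgroups of $G$ that contain a non-trivial $P$-element. For $H\in\mathcal H$ let $H^\circ$ be generated by the $P$-elements of $H$. The $P$-elements of a Sylow subgroup of $H$ form a group $R$, which is unique up to $H^\circ$-conjugacy; put $s(H)=|R|$. Thus $H=H^\circ N_H(R)$. We construct homomorphisms $\theta_H\colon H\to\Gamma$, up to conjugation in $\Gamma$, such that:
\begin{enumerate}
\item[(1)] $\theta_H$ kills $H^\circ$, and $\theta_{N(P)}$ is the projection;
\item[(2)] the $\theta_H$ are compatible with conjugation in $G$ and with inclusions in $\mathcal H$;
\item[(3)] $\theta_H$ maps $H$-torsors that are fillable in $G$ to null torsors.
\end{enumerate}
Such systems resemble those that occur for endotrivial modules, cf.~\cite{Gro}.

We use descending induction on $s(H)$. If $R$ is conjugate to $P$, let $\vartheta\colon N(R)\to\Gamma$ be the conjugated projection. Otherwise $N(R)\in\mathcal H$ by Part E, and $s(N(R))>|R|$; put $\vartheta=\theta_{N(R)}$. In both cases $\vartheta$ kills $R$ and satisfies (3). Let $c'$ be a $p'$-element of $N_{H^\circ}(R)$. By the theorem for $H^\circ$, the torsor $\kappa_{c'}$ is congruent modulo $R$ to a fillable one. So $\vartheta(c')=1$ by (N1). By Lemma \ref{transfer}, $\vartheta$ kills $N_{H^\circ}(R)$. Hence there is a unique $\theta_H$ that kills $H^\circ$ and equals $\vartheta$ on $N_H(R)$.

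Property (1) and compatibility with conjugation are clear. Let $H\le H'\in\mathcal H$. It suffices to compare $\theta_{H'}$ with $\vartheta$ on $N_{H'}(R)$. If $s(H')=|R|$, they agree by definition. Otherwise $s(N_{H'}(R))>|R|$, and both restrict to $\theta_{N_{H'}(R)}$ by induction. This proves (2). By Proposition \ref{change}(a), a fillable $H$-torsor is congruent modulo $H^\circ$ to a fillable $N_H(R)$-torsor. This proves (3).

\Part{H}{Conclusion} Lemma \ref{enlarge} gives a cover of a disc at infinity, branched only at $\infty$ with inertia group $P\gen c$, that is $\kappa_c$ modulo $P$. By Theorem \ref{split} it extends to a $G$-cover $\psi$ of $\PP^1$ whose finite branch points have inertia groups conjugate into $P$. By Proposition \ref{degen} we may assume that the tree $\Lambda$ spanned by the branch points consists of wild points. By Lemma \ref{tame} there is a finite branch point.

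Near a point of $\Lambda$, the cover $\psi$ has values in $N(Q)$, where $Q\ne1$ is the wild inertia group of the point. Cover $\Lambda$ by the interiors of finitely many such neighbourhoods, bounded by circles, and cut $\PP^1$ along these circles. On each piece $W_j$ that meets $\Lambda$, the cover has values in a group $H_j=N(Q_j)$ with $Q_j\ne1$, and $H_j=N(P)$ on the piece containing $\infty$. Every $p$-subgroup of $G$ is centralized by a non-trivial $P$-element, since a conjugate of $P$ is normal in each Sylow subgroup. So $H_j\in\mathcal H$, by Part E. We obtain $\Gamma$-covers $\theta_{H_j}\psi$ of the $W_j$, which by (1) are unramified outside $\infty$.

Two such pieces meet in a circle $\xi\in\Lambda$, with wild inertia group $Q\ne1$. Here $Q_jQ$ is a $p$-group, so $H_j\cap N(Q)\in\mathcal H$. By (2), $\theta_{H_j}\psi_\xi\cong\theta_{N(Q)}\psi_\xi$, which does not depend on $j$. So the $\Gamma$-covers patch. The other circles bounding the $W_j$ are boundaries of discs disjoint from $\Lambda$, on which $\psi$ is unramified. By (3) the $\Gamma$-cover is null on these circles. On a large circle it is $\kappa_\gamma$, where $\gamma$ is the image of $c$. By (N2) and (N1), $\gamma=1$. This contradicts the choice of $c$.
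\end{proof}

\section{Solution of embedding problems}

We now turn to an arbitrary curve. Until the proof of the Main Theorem we take $k=K$. The inverse of a local parameter at $x\in B$ identifies a neighbourhood of $x$ with a disc at infinity, so the preceding results apply near $x$.

\begin{Lemma}\label{puncture}
Let $M\lhd H$ and let $\bar\psi$ be an $H/M$-cover near $\infty$. For every sufficiently small disc at infinity $\Delta$, every lift of $\bar\psi$ on the boundary extends to a lift on $\Delta$ that is unramified outside $\infty$.
\end{Lemma}

\begin{proof}
Take $\Delta$ so small that $\bar\psi$ is induced from a cover $\Delta'\to\Delta$ by a disc, branched only at $\infty$. We may assume that $H/M$ is the group of this cover. Continue the given lift over a thin annulus and apply Proposition \ref{change}(a). This reduces us to the case in which $M$ has a normal Sylow subgroup. By Corollary \ref{plift}(c) we may then assume that $M$ is a $p'$-group. A lift is an $M$-torsor on $\Delta'$ with an equivariant structure. Torsors under $p'$-groups on the punctured disc $\Delta'$, and on its boundary, are Kummer torsors, and restriction is an equivalence between the two categories. So the lift extends.
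\end{proof}

\begin{Theorem}\label{allbutone}
Let $\pi_1(U)$ act continuously on a finite group $M$, and let $x_0\in B$. Then the map
$$H^1(\pi_1(U),M)\longrightarrow\prod_{x\in B\setminus\{x_0\}}H^1(F_x,M)$$
is surjective.
\end{Theorem}

\begin{proof}
Let $\bar\psi$ be the cover through whose group $\bar H$ the action factors, and put $H=M\rtimes\bar H$. Cohomology classes are lifts of $\bar\psi$ to $H$. Extend each given local lift to a small disc around its point. Join it to the trivial lift across an annulus, by Proposition \ref{change}(b). This gives a lift on $X$ with the right local torsors, but with extra branch points $y_1,\dots,y_n\in U$.

Let $K_0\subset K$ be a countable algebraically closed field over which $X$, $B$, $\bar\psi$ and the local lifts are defined. Near $y_j$ the cover $\bar\psi$ is trivial, so $y_j$ can be moved slightly, as in the proof of Proposition \ref{degen}. We may therefore assume that $(y_1,\dots,y_n)$ is a generic point of $X^n$ over $K_0$. Let $\Delta$ be a disc around $x_0$ as in Lemma \ref{puncture}, containing no other point of $B$. An automorphism of $K/K_0$ carries all $y_j$ into the interior of $\Delta$, and it preserves $\bar\psi$ and the local conditions. Now replace the lift on $\Delta$ by the one given by Lemma \ref{puncture}.
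\end{proof}

\begin{Proposition}\label{single}
In the situation of the Main Theorem, suppose that $P_x=1$ for $x\ne x_0$, and write $P=P_{x_0}$ and $\phi=\phi_{x_0}$. Then $\bar\psi$ has a surjective lift whose restrictions are, after conjugation, equal to $\phi_x$ for $x\ne x_0$ and congruent to $\phi$ modulo $P$ at $x_0$.
\end{Proposition}

\begin{proof}
We use induction on $|N|$ and assume $N\ne1$. Let $N_0$ be the subnormal closure of $P$ in $G$. It is normalized by $\im(\phi)$, and $N_0=\gen{P^{N_0}}$. By Theorem \ref{whole}, Proposition \ref{descend} applies to $P\le N_0$.

\Part{A}{From $N_0$ to $P$} It suffices to find a lift $\psi$, not necessarily surjective, that induces $\phi_x$ for $x\ne x_0$ and is congruent to $\phi$ modulo $N_0$ at $x_0$. Indeed, on a small disc around $x_0$ both $\psi$ and $\phi$ are then covers with group $N_0\cdot\im(\phi)$, congruent modulo $N_0$. By Proposition \ref{descend}(a), change $\psi$ on an annulus so that on the circle nearer to $x_0$ it is congruent to $\phi$ modulo $P$.

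Beyond this circle choose a small disc on which $\phi$ is trivial, and place on it the connected $N_0$-cover of Proposition \ref{descend}(b). By Corollary \ref{plift}(b),(c), the rest of the disc around $x_0$ has a cover congruent to $\phi$ modulo $P$ that matches both and is unramified outside $x_0$. The resulting cover of $X$ lifts $\bar\psi$ and satisfies all local conditions.

The stabilizer $G_1$ of one of its components contains $N_0$, and $G_1N=G$. By Wielandt's theorem on joins, $N'=\gen{N_0^{G_1}}\le G_1$ is subnormal in $N$. Its normal closure in $N$ is $\gen{N_0^G}=N$. Hence $N'=N$ and $G_1=G$.

\Part{B}{A normal subgroup} There is a non-trivial $M\lhd G$, contained in $N$, of one of the following kinds:
\begin{enumerate}
\item[(i)] $M$ is an elementary abelian $p$-group;
\item[(ii)] $M$ is abelian, and is generated by the conjugates of some $M_1\le N_0$;
\item[(iii)] $M$ is the direct product of the conjugates of a non-abelian simple group $M_1\le N_0$.
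\end{enumerate}
To see this, take a simple subnormal subgroup of $N_0$. If it is non-abelian, we get (iii). If it has order $p$, then $O_p(N)\ne1$ and we get (i). Suppose that it has prime order $\ell\ne p$, and put $L=O_\ell(N)$. Then $N_0$ is subnormal of $\ell$-power index in $LN_0$. So it contains all Sylow $p$-subgroups of $LN_0$, and it is generated by them. Hence $L$ normalizes $N_0$. The non-trivial normal subgroup $L\cap N_0$ of $L$ meets the centre of $L$, and $M_1=N_0\cap Z(L)$ gives (ii).

\Part{C}{Lifting through $M$} By induction there is a surjective solution $\psi'$ for $G/M$. After conjugating the local data, we may assume that $\phi_x$ lifts $\psi'$ for $x\ne x_0$. Replacing $\phi$ by a common lift of $\phi$ modulo $P$ and $\psi'_{x_0}$, we may assume the same at $x_0$. By projectivity $\psi'$ has a lift to $G$. Let $\pi_1(U)$ act on $M$ through it. The lifts of $\psi'$ are then classified by $H^1(\pi_1(U),M)$, and the $\phi_x$ define classes $\alpha_x\in H^1(F_x,M)$.

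In case (i), $H^2_c(U,M)=0$, since $X$ has $p$-cohomological dimension at most $1$. So some global class induces all $\alpha_x$; compare \cite{Ha00}. Part A applies.

In cases (ii) and (iii) we have $M\le N_G(M_1)$. Let $U'\to U$ be the subcover of $\psi'$ belonging to $N_G(M_1)$. It is connected, because $\psi'$ is surjective. The group induced from the $\pi_1(U')$-group $M_1$ maps onto $M$, and isomorphically in case (iii). By Shapiro's lemma \cite[I.5.8]{Se94} we get compatible maps
$$H^1(\pi_1(U'),M_1)\to H^1(\pi_1(U),M),\qquad\prod_{x'\mid x}H^1(F_{x'},M_1)\to H^1(F_x,M).$$
The local maps are surjective, in case (ii) by Remark \ref{facts}(b). Choose preimages $(\alpha_{x'})$ of the $\alpha_x$. Let $x_0'$ be the point above $x_0$ that corresponds to the trivial double coset. Its factor of the induced group maps into the subgroup $M_0$ generated by the $\im(\phi)$-conjugates of $M_1$, and $M_0\le N_0$ is normal in $M$.

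By Theorem \ref{allbutone} for $U'$, some global class induces $\alpha_{x'}$ for all $x'\ne x_0'$. Its image induces $\alpha_x$ for $x\ne x_0$, and agrees with $\alpha_{x_0}$ in $H^1(F_{x_0},M/M_0)$. Part A applies again.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The data are defined over a countable algebraically closed subfield of $k$, which embeds into $K$. By Remark \ref{facts}(e) and base change we may assume $k=K$.

We first ignore the condition on the images and use induction on the number of $x$ with $P_x\ne1$. If there is none, then $N=1$. Otherwise choose such a point $x_0$ and put $N_1=\gen{P_{x_0}^G}$. By induction there is a surjective solution $\psi'$ for $G/N_1$. After conjugating the local data, replace each $\phi_x$ by a common lift, inside $P_x\cdot\im(\phi_x)$, of $\phi_x$ modulo $P_x$ and $\psi'_x$. Then apply Proposition \ref{single} to $\psi'$, with kernel $N_1$.

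Finally apply Lemma \ref{enlarge} at each $x\in B$. This makes the local image equal to $P_x\cdot\im(\phi_x)$, and changes neither the congruences nor the quotient by $N$. The cover stays connected, since it is unchanged outside arbitrarily small discs.
\end{proof}

Our method gives no useful bound on the conductors at the points with $P_x\ne1$, and it does not decide which tame covers exist. It does show that the tame covers are the only constraint on inertia groups.

\begin{Corollary}\label{das}
For $x\in B$ let $I_x=P_x\rtimes C_x\le G$, with $P_x$ a $p$-group and $C_x$ a cyclic $p'$-group, and let $N$ be the normal closure of the $P_x$ in $G$. Then every connected unramified $G/N$-cover of $U$ with inertia groups $I_xN/N$ is the quotient of a connected unramified $G$-cover of $U$ with inertia groups $I_x$. In particular, if $N=G$, such a $G$-cover always exists.
\end{Corollary}

\begin{proof}
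Choose the decomposition group at $x$ so that it maps onto $I_xN/N$. This map factors through the tame quotient $\prod_{\ell\ne p}\Z_\ell$. A generator of a quotient of $C_x$ lifts to a generator of $C_x$, so the map lifts to an epimorphism $\phi_x\colon\Gal(F_x)\to C_x$. Apply the Main Theorem.
\end{proof}

Taking $N=G$ and a Sylow subgroup for $P_{x_0}$, we also solve the Grunwald problem for quasi-$p$ groups with a single auxiliary branch point.

\begin{Corollary}
Let $G$ be a quasi-$p$ group and let $x_0\in B$. Any family of $G$-torsors over the fields $F_x$, $x\in B\setminus\{x_0\}$, is induced by a connected unramified $G$-cover of $U$. \qed
\end{Corollary}

\end{document}
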